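\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bdd}{\partial}

\begin{document}

\title{A Freiheitssatz for Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V \cup_F W$ be a Heegaard splitting of a compact orientable $3$-manifold $M$, with $V$ a handlebody of genus $g \geq 2$. We show that if the splitting has Hempel distance at least $77$, then every proper free factor of $\pi_1(V)$ injects into $\pi_1(M)$. So any $g-1$ of the generators given by any spine of $V$ generate a free group of rank $g-1$. This is the Freiheitssatz asked for by Weidmann, under a hypothesis that does not depend on the genus.
\end{abstract}

\maketitle

\section{Introduction}

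In \cite[Question 7.1]{Go} Richard Weidmann asks for a version, for Heegaard splittings, of Magnus's Freiheitssatz for one-relator groups. If $x_1, \dots, x_g \in \pi_1(M)$ are the generators given by a spine of a Heegaard handlebody, when is $\langle x_1, \dots, x_{g-1} \rangle$ free of rank $g-1$? He notes that this holds for the examples of Namazi \cite{Na} and Namazi--Souto \cite{NS}, whose hyperbolic metrics are approximately known. Minsky and Moriah \cite{MM} use knot complements and Dehn filling to obtain examples with the related property of primitive stability. There are now geometric descriptions of all sufficiently complicated splittings with bounded combinatorics \cite{BMNS}, and effective hyperbolization for splittings of large Hempel distance \cite{HJ}. In these results the meaning of ``complicated'' or ``large'' depends on the genus.

We show here that the Freiheitssatz holds for every splitting of distance at least $77$, whatever its genus, and for every choice of spine. Moreover, two loops in the handlebody, each of which misses some essential disk, are freely homotopic in $M$ only if they are freely homotopic in the handlebody (Theorem \ref{thm:main}).

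The proof is combinatorial and does not use geometrization. We take one meridian from each side, chosen to intersect as little as possible (Section \ref{sect:minimal}). After a digression on the square tiling that they define (Section \ref{sect:grids}), we bound the length of a family of parallel arcs in a singular surface (Section \ref{sect:bands}). This gives an analogue of Greendlinger's lemma from small cancellation theory \cite{LS}: a loop in one side that dies in $M$ must follow a long subarc of the meridian of the other side (Section \ref{sect:singular}). A version of Whitehead's cut vertex argument then shows that a loop in a proper free factor cannot do this (Section \ref{sect:main}). Singular disks were studied combinatorially by Lackenby \cite{La} in a different setting, that of a handlebody attached to a simple manifold.

\section{Minimal pairs of meridians} \label{sect:minimal}

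Let $M = V \cup_F W$ be a genus $g \geq 2$ Heegaard splitting of a compact orientable $3$-manifold. Here $V$ is a handlebody and $W$ is a handlebody or a non-trivial compression body. A loop in $F$, not necessarily simple, is {\em essential} if it is non-trivial in $\pi_1(F)$. A {\em meridian} of $V$ or $W$ is an essential simple closed curve in $F$ that bounds a disk on that side. Write $d$ for distance in the curve complex of $F$ and $i$ for geometric intersection number. The {\em distance} of the splitting \cite{He} is the least value of $d$ between a meridian of $V$ and a meridian of $W$.

Fix transverse meridians $a = \bdd A$ of $V$ and $b = \bdd B$ of $W$ for which
$$I = |a \cap b|$$
is least among all pairs of meridians, separating or not. For a path or loop $\gamma$ in general position in $F$, or in a cover of $F$, let $|\gamma|_a$ and $|\gamma|_b$ be the numbers of times that it crosses (lifts of) $a$ and $b$.

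Two covers of $F$ will be used. The first is the universal cover $\hat F$. Since $a$ and $b$ are in minimal position, a lift of $a$ and a lift of $b$ cross at most once in $\hat F$. The second is the preimage $X$ of $F$ in the universal cover of $W$. It is a planar surface, and the loops of $F$ that lift to loops in $X$ are those that are null-homotopic in $W$. The lifts of $b$ to $X$ will be called {\em circles}. Each circle separates $X$ and has exactly $I$ crossings with lifts of $a$.

Everything in Sections \ref{sect:minimal}--\ref{sect:bands} remains true with the roles of $(V, a)$ and $(W, b)$ exchanged. The first lemma uses the familiar shortest loop argument for planar covers; compare \cite{Ma}.

\begin{lemma} \label{lemma:systole}
If $\gamma$ is an essential loop in $F$ that is null-homotopic in $W$, then $|\gamma|_a \geq I$.
\end{lemma}

\begin{proof}
Give $F$ a Riemannian metric in which a neighborhood of $a$ is a flat cylinder of height $1$. Make the circumference of the cylinder, and the rest of $F$, so small that $\gamma$ is homotopic to a loop of length less than $|\gamma|_a + 1$. Let $c$ be a shortest essential loop in $X$. It is an embedded geodesic, since otherwise it splits into two shorter loops, one of them essential. The group of covering translations is torsion-free, so the translates of $c$ are distinct geodesics.

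Suppose that two translates meet. Since $X$ is planar they cross at least twice. Two crossing points divide them into four arcs. The shortest of these, together with either arc of the other translate, forms a loop no longer than $c$. One of these two loops is essential, and rounding its corners shortens it, a contradiction.

So $c$ projects to a simple closed curve in $F$, which is a meridian of $W$ by Dehn's lemma. It traverses the cylinder at least $I$ times, so $I < |\gamma|_a + 1$.
\end{proof}

A {\em wave} for $b$ is a path in $F$ that meets $b$ exactly at its ends, lifts to a path in $X$ with both ends on the same circle, and is not homotopic in $F$, rel its ends, into $b$. It need not be embedded. Closing up its lift by an arc of the circle that crosses lifts of $a$ at most $I/2$ times gives:

\begin{cor} \label{cor:wave}
Any wave $\omega$ for $b$ has $|\omega|_a \geq I/2$.
\end{cor}

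The next lemma is the usual count for a band sum along parallel arcs; see for example the proof of \cite[Lemma 3.2]{Sc}.

\begin{lemma} \label{lemma:stack}
At most $I/2$ lifts of $a$ cross both of two distinct lifts of $b$ in $\hat F$.
\end{lemma}

\begin{proof}
We may assume that no third lift of $b$ separates the two. The lifts of $a$ that cross both are consecutive along each. If there are more than $I/2$ of them, choose $t$ consecutive ones, with $I/2 < t \leq I$. In $X$ they give $t$ parallel arcs from a circle $b_0$ to a circle $b_1$. By Corollary \ref{cor:wave}, applied to a push-off of one arc, $b_0 \neq b_1$.

The band sum of $b_0$ and $b_1$ along a strip containing the $t$ arcs crosses lifts of $a$ only $2(I - t) < I$ times, so it is inessential. Thus $b_0$ and $b_1$, suitably oriented, are freely homotopic in $X$. This is impossible: in a hyperbolic metric for which $b$ is geodesic they are distinct closed geodesics.
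\end{proof}

From now on let
$$\Lambda = 2 \cdot 10^7 g \qquad \text{and} \qquad \delta = 1/100.$$

\begin{defin} \label{defin:thick}
Let $P, Q \geq \Lambda$ be integers. The pair $a, b$ is {\em $(P,Q)$-thick} if no essential loop $\gamma$ has both $|\gamma|_b \leq P$ and $|\gamma|_a \leq Q$.
\end{defin}

In Sections \ref{sect:grids}--\ref{sect:singular} we assume that the pair is $(P,Q)$-thick. When $V$ and $W$ are exchanged, so are $P$ and $Q$. Considering push-offs of $a$ and $b$ shows that $P, Q < I$. Set $E = I/\max\{P,Q\}$. Then
\begin{equation} \label{eq:E}
E > 1, \qquad EP \leq I, \qquad EQ \leq I, \qquad I \leq EPQ/\Lambda.
\end{equation}

Thickness also implies that the components of $F - (a \cup b)$, which we call {\em regions}, are disks. None is a bigon. A region with more than four sides is {\em singular}. An Euler characteristic count shows that there are at most $4g - 4$ singular regions.

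\section{Digression on grids and short loops} \label{sect:grids}

The cell structure on $F$ dual to $a \cup b$ has one square for each point of $a \cap b$. Make each a unit Euclidean square, with $a$ as its horizontal midline and $b$ as its vertical midline. This gives a flat metric on $F$, with a cone point of angle at least $3\pi$ in each singular region. The induced metric on $\hat F$ is CAT(0), and the lifts of $a$ and $b$ are geodesics. Since $F$ has area $I$, a flat rectangle of much greater area must wrap many times around a cylinder. We need the following quantitative form of this.

\begin{lemma} \label{lemma:grid}
Suppose that in $\hat F$ each of $\ell \geq 2$ lifts of $b$ crosses each of $w \geq 2$ lifts of $a$, and that $\ell w \geq 18 I$. Then $F$ contains an essential loop $z$ with
$$|z|_b \leq \frac{6I}{w}, \qquad |z|_a \leq \frac{6I}{\ell}, \qquad |z|_a \leq \frac{18 I}{\ell w}\Big(\frac I2 - w\Big).$$
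\end{lemma}

\begin{proof}
The outermost of the given lifts bound a geodesic quadrilateral with four right angles. By Gauss--Bonnet it contains no cone point. So $\hat F$ contains a Euclidean rectangle $R$ made of $\ell$ columns and $w$ rows of squares. We use Euclidean coordinates in $R$.

Suppose that a non-trivial covering translation $\phi$ takes the center $x$ of one square of $R$ to the center $y$ of another. It preserves orientation and the horizontal line field. So near $x$ it agrees with a map $T$ of the form $p \mapsto p + (y - x)$ or $p \mapsto x + y - p$. By continuation it agrees with $T$ on the convex set $R \cap T^{-1}(R)$. In the second case it would fix the midpoint of $x$ and $y$. Hence $T$ is the translation. In particular the segment $[x,y]$ and its images under the powers of $\phi$ form a geodesic axis for $\phi$.

Choose a central subrectangle $R_0$ with $\lceil \ell/3 \rceil$ columns and $\lceil w/3 \rceil$ rows, so that $y + y' - x \in R$ whenever $x, y, y'$ are centers of squares of $R_0$. Some $n \geq \ell w/(9I) \geq 2$ of these centers have the same image in $F$. We claim that they are collinear. Let $x, y = \phi(x)$ and $y' = \phi'(x)$ be three of them. Then $\phi\phi'(x) = y + y' - x = \phi'\phi(x)$, so $\phi$ and $\phi'$ commute. As elements of $\pi_1(F)$ they therefore have a common non-trivial power $\psi$. Their two axes through $x$ both contain $\psi(x)$, so by uniqueness of geodesics the axes have the same direction at $x$. This proves the claim.

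Let $(r,s)$ be the vector between the two extreme points of the $n$, and let $\phi$ be the corresponding covering translation. Then $|r| < \ell/3$ and $|s| < w/3$. The rectangles $R$ and $\phi(R)$ have $\ell - |r| \geq 2$ lifts of $b$ in common, and these are crossed by all of the $w + |s|$ lifts of $a$ that run through $R \cup \phi(R)$. So Lemma \ref{lemma:stack} gives $|s| \leq I/2 - w$.

Two of the $n$ points differ by a vector $\theta(r,s)$ with $0 < \theta \leq 1/(n-1) \leq 18I/(\ell w)$. The segment between them, moved slightly into general position, projects to an essential loop $z$ with $|z|_b = \theta|r|$ and $|z|_a = \theta|s|$.
\end{proof}

\section{Bands and their drift} \label{sect:bands}

\begin{defin} \label{defin:band}
A {\em band} for $W$ consists of distinct circles $b_1, \dots, b_N$ in $X$ and two paths $\sigma, \sigma'$ from $b_1$ to $b_N$, called its {\em sides}. Each side meets $b_1, \dots, b_N$ once each, transversely and in this order, and meets no other circle.

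The pair of points $p_k = \sigma \cap b_k$, $q_k = \sigma' \cap b_k$ is the $k$th {\em rung}. Of the two arcs of $b_k$ between these points, one that crosses lifts of $a$ the fewer times is the {\em short arc}, and its number of crossings is the {\em width} $w_k \leq I/2$ of the rung. The {\em drift} of the band is $h = |\sigma|_a + |\sigma'|_a$.

The band is {\em flat} if $\sigma$ and $\sigma'$ have lifts to $\hat F$ that begin on a common lift of $b$ and end on a common lift of $b$.
\end{defin}

A band with $N$ rungs consists of $N-1$ {\em steps}, and any set of consecutive rungs determines a sub-band. A band with one rung is flat. The {\em outline} of a band is the loop in $X$ formed by its sides and the short arcs of its first and last rungs.

\begin{lemma} \label{lemma:flat}
Consider a band with $N$ rungs and drift $h$.
\begin{enumerate}
\item If it is flat, then there are $N$ lifts of $b$ in $\hat F$ all crossed by at least $\max_k w_k - h$ common lifts of $a$.
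\item If it is not flat, then $w_1, w_N \geq I/2 - h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take lifts $\hat\sigma, \hat\sigma'$ as in the definition. Let $\hat b_1, \dots, \hat b_N$ be the lifts of $b$ met by $\hat\sigma$. Each intermediate one separates $\hat b_1$ from $\hat b_N$, so $\hat\sigma'$ meets them all too. At least $w_k$ lifts of $a$ cross $\hat b_k$ between $\hat\sigma$ and $\hat\sigma'$. At most $h$ of these meet $\hat\sigma \cup \hat\sigma'$. The rest separate $\hat\sigma$ from $\hat\sigma'$ and so cross every $\hat b_j$.

(2) The outline is essential, so $w_1 + w_N + h \geq I$ by Lemma \ref{lemma:systole}. Each width is at most $I/2$.
\end{proof}

So the two sides of a non-flat band with small drift begin at almost antipodal points. The next lemma says that they cannot be moved much closer together.

\begin{lemma} \label{lemma:singular}
Suppose a band is not flat and has drift $h \leq I/8$. Then some singular region is joined to the projection of $\sigma$ by a path that misses $b$ and crosses $a$ at most $h + 1$ times.
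\end{lemma}

\begin{proof}
Orient the circles $b_k$ so that $\sigma$ crosses each from left to right. Close up $\sigma \cup \sigma'$ in two ways: by the two arcs of $b_1$ and $b_N$ that leave $\sigma$ in the positive direction, and by the two that leave it in the negative direction. Both loops are essential, since the band is not flat. Together they cross lifts of $a$ exactly $2I + 2h$ times, so one of them, $\gamma$, has $|\gamma|_a \leq I + h$.

If the conclusion fails, then no singular region obstructs translating $\sigma$ vertically through a distance $h + 1$ in either direction. Each step of $\sigma$ enters a column of four-sided regions through one vertical side and leaves through the other, because it joins distinct circles. So the translation moves the two ends of $\sigma$ both positively or both negatively along their circles, and we may choose it to move both into the closing arcs of $\gamma$. By Lemma \ref{lemma:flat} each of these arcs has at least $I/2 - h \geq h + 1$ crossings. The translation does not change $|\sigma|_a$. Hence $\gamma$ is homotopic to a loop with at most $I + h - 2(h+1) < I$ crossings, contradicting Lemma \ref{lemma:systole}.
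\end{proof}

Call a rung {\em narrow} if its width is at most $\delta EQ$ and {\em wide} otherwise.

\begin{prop} \label{prop:wide}
If a band for $W$ has drift $h$ and $N$ rungs, all of them wide, then
$$\frac NP \leq 2\delta^2 E + 4\delta\, \frac hQ.$$
\end{prop}

\begin{proof}
We first show that
\begin{equation} \label{eq:smalldrift}
h \leq \delta EQ/2 \quad \Longrightarrow \quad N \leq 2\delta^2 EP.
\end{equation}
Note that in this case $h \leq I/8$. Starting at the first rung, take the shortest sub-band that is not flat, and call it a {\em window}. Start again at its last rung, and continue for as long as possible. This divides the steps among a sequence of windows and a final flat sub-band, which may be a single rung.

Suppose the final sub-band has $\ell \geq \delta^2 EP$ rungs. Lemma \ref{lemma:flat} gives $\ell$ lifts of $b$ crossed by $w \geq \delta EQ/2$ lifts of $a$. By (\ref{eq:E}), $\ell w \geq \delta^3 \Lambda I/2 \geq 18 I$. Lemma \ref{lemma:grid} and (\ref{eq:E}) then give an essential loop $z$ with
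$$|z|_b \leq \frac{12 I}{\delta EQ} \leq \frac{12P}{\delta\Lambda} \leq P, \qquad |z|_a \leq \frac{6I}{\delta^2 EP} \leq \frac{6Q}{\delta^2\Lambda} \leq Q.$$
This contradicts thickness. So the final sub-band has fewer than $\delta^2 EP$ rungs.

Next consider a window with $n \geq 72$ steps and drift $h'$; call such a window {\em long}. Its first rung has width at least $I/2 - h'$, and its first $n$ rungs form a flat band. So there are $n$ lifts of $b$ crossed by $w \geq I/2 - 2h' \geq I/4$ lifts of $a$. Lemma \ref{lemma:grid} gives an essential loop $z$ with $|z|_b \leq 24$ and $|z|_a \leq 144h'/n$. By thickness,
\begin{equation} \label{eq:long}
n < 144h'/Q, \qquad \text{and in particular} \qquad h' > Q/2.
\end{equation}

Group the windows into blocks of $4g$ consecutive windows, with perhaps one incomplete block at the end. By (\ref{eq:long}), a block of drift $H$ has at most $288g + 144H/Q$ steps. We claim that a complete block has $H \geq Q/3$. This is clear if it contains a long window. If it does not, apply Lemma \ref{lemma:singular} to each of its windows. Two of them are joined to the same singular region. Going from that region to $\sigma$, along $\sigma$, and back to the region gives a loop $z$ with $|z|_b \leq 288g \leq P$ and $|z|_a \leq 2H + 2$. It is essential, since the ends of its lift to $X$ are separated by a circle. So $2H + 2 > Q$, which proves the claim.

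Thus a complete block has at most $(864g + 144)H/Q \leq 1000gH/Q$ steps. Adding everything up,
$$N \leq \delta^2 EP + 288g + 1000g\,h/Q \leq \delta^2 EP + 293gE \leq 2\delta^2 EP,$$
since $\delta^2 P \geq 2000g$. This is (\ref{eq:smalldrift}).

For general $h$, divide the rungs, in order, into maximal groups that determine sub-bands of drift at most $\delta EQ/2$. Each group but the last, together with the step that follows it, has drift more than $\delta EQ/2$. So there are at most $1 + 2h/(\delta EQ)$ groups. Now apply (\ref{eq:smalldrift}) to each.
\end{proof}

\section{Singular disks and annuli} \label{sect:singular}

Let $\tilde V$ be the universal cover of $V$. A loop $u$ in the interior of $V$ is {\em reduced} if it is transverse to $A$ and meets $A$ as few times as possible in its free homotopy class. By a lift of $u$ we mean a lift to $\tilde V$ of the bi-infinite periodic path that $u$ defines. A lift of a reduced loop meets each lift of $A$ at most once.

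\begin{defin} \label{defin:reads}
Let $\sigma$ be a path in $F$ with ends on $a$. A reduced loop $u$ {\em reads} $\sigma$ if the lifts of $A$ met by some lift of $\sigma$ to $\tilde V$, listed in order, are crossed consecutively by some lift of $u$, in one direction or the other.
\end{defin}

In this section $f: \Delta \to M$ is a map taking $\bdd\Delta$ to reduced loops in $V$, and one of the following holds:
\begin{itemize}
\item $\Delta$ is a disk, and its boundary loop is not null-homotopic in $V$.
\item $\Delta$ is an annulus, and its boundary loops are not null-homotopic in $M$ and not freely homotopic in $V$.
\end{itemize}
In either case $f(\Delta)$ must meet $F$, and a simple closed curve in $\Delta$ whose image is null-homotopic in $M$ bounds a disk in $\Delta$.

Put $f$ in general position with respect to $F \cup A \cup B$. Then $\Gamma = f^{-1}(F)$ is a non-empty union of simple closed curves, which we also regard as loops in $F$. Define
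$$\|\Gamma\| = \frac{|\Gamma|_a}{Q} + \frac{|\Gamma|_b}{P}.$$
Among all general position maps with the given boundary values, choose $f$ to minimize first $\|\Gamma\|$, then the number of components of $\Gamma$, and then the total number of closed components of $f^{-1}(A)$ and $f^{-1}(B)$.

\begin{lemma} \label{lemma:basic}
Every component of $\Gamma$ is essential in $F$, and $f^{-1}(A)$ and $f^{-1}(B)$ consist of arcs. If an arc of $\Gamma$ between successive crossings with $b$ lifts to $X$ with both ends on one circle, then it is a wave for $b$. The corresponding statement holds for $a$.
\end{lemma}

\begin{proof}
A component of $\Gamma$ that is inessential in $F$ bounds a disk in $\Delta$. Redefine $f$ to map this disk into $F$, and then push the disk off $F$. This contradicts the choice of $f$. A closed component of $f^{-1}(A)$ or $f^{-1}(B)$ is removed in the same way, by mapping the disk that it bounds into $A$ or $B$.

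If the arc in the statement is not a wave, its lift to $\hat F$ has both ends on one lift of $b$. Each lift of $a$ crossing the segment between these ends must cross the arc. So a homotopy of the arc onto that segment, and then slightly across $b$, lowers $|\Gamma|_b$ by $2$ and does not raise $|\Gamma|_a$. It extends to a homotopy of $f$ that lowers $\|\Gamma\|$.
\end{proof}

In particular $\|\Gamma\| > 0$. Call the arcs of $f^{-1}(A)$ and of $f^{-1}(B)$ {\em rungs}. Cutting $\Delta$ along $\Gamma$ and the rungs divides it into {\em faces}, each of which maps into $V$ or into $W$. For a face $\varphi$ let $s(\varphi)$ be the number of copies of rungs in its boundary. Call $\varphi$ {\em regular} if it is a disk with $s(\varphi) = 2$ and, when it is lifted to the universal cover of $V$ or $W$, its two rungs lie in different lifts of $A$ or $B$.

The regular faces join the rungs into maximal chains, and every rung lies in exactly one chain. A chain is {\em closed} if it is cyclic, in which case its faces form an annulus, and {\em open} otherwise. An open chain may be a single rung.

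\begin{lemma} \label{lemma:count}
There are at most $4\|\Gamma\|/E$ open chains.
\end{lemma}

\begin{proof}
Let $m$ be the number of arcs of $\Gamma$ that are waves for $a$ or for $b$, plus twice the number of disk faces with $s = 0$. The waves for $b$, and the boundaries of the disk faces in $W$ with $s=0$, have disjoint interiors in $\Gamma$. By Corollary \ref{cor:wave} each of the former contributes at least $I/2 \geq EQ/2$ to $|\Gamma|_a$. By Lemma \ref{lemma:systole} each of the latter contributes at least $EQ$. The same holds on the other side, so $mE \leq 2\|\Gamma\|$.

Let $\kappa(\varphi) = \chi(\varphi) - s(\varphi)/2$. Then $\sum \kappa(\varphi) = \chi(\Delta) \geq 0$. A face with $\kappa > 0$ is a disk with $s \leq 1$. Since $\bdd\Delta$ maps to reduced loops, Lemma \ref{lemma:basic} shows that a disk with $s = 1$ has a wave in its boundary, and that an irregular disk with $s = 2$ has two. So the positive values of $\kappa$ sum to at most $m/2$, and the values of $s$ on irregular faces with $\kappa \geq 0$ sum to at most $m$. A face with $\kappa < 0$ has $s \leq -6\kappa$, so the values of $s$ on these faces sum to at most $3m$.

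Each open chain has two ends, each a copy of a rung in an irregular face. So there are at most $2m$ open chains.
\end{proof}

A chain is {\em inner} if its rungs have both ends on $\Gamma$. Every chain in $W$ is inner. Lifting an open inner chain to the universal cover of $W$ or $V$ gives a band in the sense of Definition \ref{defin:band}, whose sides are lifts of arcs of $\Gamma$. A closed inner chain can be unrolled to give arbitrarily long bands. By its drift we mean the drift of one full turn.

\begin{lemma} \label{lemma:chain}
Suppose a chain in $W$ has $N$ rungs and drift $h$. Let $\epsilon = 1$ if it is open and $\epsilon = 0$ if it is closed. Then
$$\frac{2N}{P} \leq 8\delta E\epsilon + 32\delta\, \frac hQ.$$
The same holds for inner chains in $V$, with $P$ and $Q$ exchanged.
\end{lemma}

\begin{proof}
First consider a sub-chain of $n \geq 2$ distinct rungs whose first and last rungs are narrow and whose drift is at most $EQ/2$. Its outline crosses $a$ at most $(2\delta + \frac12)EQ < I$ times, so it is null-homotopic in $F$. Let $T \subset \Delta$ be the rectangle between the first and last rungs, extended slightly beyond each. Homotope $f$ near the two ends of $T$ so that they map to paths in $F$ parallel to the two short arcs. Then $f|\bdd T$ is null-homotopic in $F$, so we may redefine $f$ to map $T$ into $F$, and then push $T$ into $V$. The effect on $\Gamma$ is to replace the two sides of $T$ by its two ends. This removes $2n$ crossings with $b$ and adds at most $2\delta EQ$ crossings with $a$. By the choice of $f$,
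\begin{equation} \label{eq:cut}
n \leq \delta EP.
\end{equation}
This inequality also holds trivially when $n = 1$.

Now consider any sub-chain of distinct rungs with drift at most $EQ/2$. Apply (\ref{eq:cut}) from its first narrow rung to its last, if it has any, and apply Proposition \ref{prop:wide} to the at most two wide pieces that remain. Its number of rungs is then seen to be at most
$$(\delta E + 4\delta^2 E + 2\delta E)P \leq 4\delta EP.$$
The rungs of the whole chain can be divided into at most $1 + 2h/(EQ)$ such sub-chains. So
$$N/P \leq 4\delta E + 8\delta h/Q.$$
This proves the lemma for open chains, and also for closed chains with $h \geq EQ/2$.

Finally suppose the chain is closed and $h < EQ/2$. If some rung is narrow, homotope it onto its short arc. Cutting the annulus along this rung leaves a disk whose boundary is, as above, null-homotopic in $F$. So $f$ can be redefined to map the whole annulus into $F$ and then into $V$, which lowers $\|\Gamma\|$. Hence all the rungs are wide. Apply Proposition \ref{prop:wide} to $k$ turns of the unrolled chain and let $k \to \infty$, to get $N/P \leq 4\delta h/Q$.
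\end{proof}

Here is the analogue of Greendlinger's lemma. A single point of $a \cap b$ counts as a subarc of $b$.

\begin{prop} \label{prop:green}
Some boundary loop of $\Delta$ reads a subarc $\beta$ of $b$ that meets $a$ in $t$ points, where $16gPt > Q$.
\end{prop}

\begin{proof}
Call a chain {\em outer} if its rungs run from $\Gamma$ to $\bdd\Delta$. Such a chain lies in $V$. Let $N$ be its number of rungs and $h$ the number of times that its side in $\Gamma$ crosses $b$, and define $\epsilon$ as before. Suppose that every outer chain satisfies
\begin{equation} \label{eq:outer}
\frac NQ \leq 8\delta E\epsilon + 32\delta\, \frac hP.
\end{equation}
Add these inequalities to those of Lemma \ref{lemma:chain} for all the inner chains. Each crossing of $\Gamma$ with $a \cup b$ is the end of exactly one rung, so the left sides sum to $\|\Gamma\|$. Each crossing is counted at most once among the numbers $h$. So, by Lemma \ref{lemma:count},
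$$\|\Gamma\| \leq 8\delta E \cdot \frac{4\|\Gamma\|}{E} + 32\delta\|\Gamma\| = 0.64\, \|\Gamma\|,$$
a contradiction.

Hence (\ref{eq:outer}) fails for some outer chain, and for this chain $N > (h + \epsilon)Q/(4P)$. The crossings with $b$ cut its side in $\Gamma$ into $h + \epsilon$ paths, one of which contains more than $Q/(4P)$ ends of rungs. (If $h + \epsilon = 0$, unroll the chain to get such a path.) So a boundary loop $u$ reads a path $\sigma$ that misses $b$ and meets $a$ exactly $n = \lfloor Q/(4P) \rfloor + 1 \leq Q$ times, counting its ends.

Each of the $n - 1$ arcs into which $a$ cuts $\sigma$ joins two different sides of a region. No two of these arcs lie in the same region. Otherwise we would get a loop that misses $b$ and crosses $a$ at most $Q$ times, and it would be essential since the ends of its lift to $\tilde V$ are separated by a lift of $A$. So at most $4g - 4$ of the arcs lie in singular regions. Hence some subpath of $\sigma$ meets $a$ in $t \geq n/(4g-3)$ points and passes only through four-sided regions. Slide this subpath sideways, keeping its crossings on $a$, until it lies in $b$. Since $t \leq Q < I$ it becomes an embedded arc $\beta$. The loop $u$ reads $\beta$, and $16gPt \geq 4Pn > Q$.
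\end{proof}

\section{The Freiheitssatz} \label{sect:main}

We no longer assume that $a, b$ is thick. The constants so far are polynomial in $g$. That polynomial bounds on intersection number give absolute bounds on distance is an observation of Aougab \cite{Ao} and Bowditch \cite{Bo}. We use it in this form.

\begin{lemma} \label{lemma:distance}
Let $k \geq 1$. If essential simple closed curves $x, y$ in $F$ have $i(x,y) < (2g-1)^k$, then $d(x,y) \leq 2k$.
\end{lemma}

\begin{proof}
By Euler characteristic, two curves that fill $F$ cross at least $2g - 1$ times. So if $i(x,y) \leq 2g-2$ then $d(x,y) \leq 2$.

Otherwise put the curves in minimal position, with $n$ crossings, and take a subarc of $x$ containing exactly $2g - 1$ of them. These points cut $y$ into $2g-1$ arcs, one of which has at most $n/(2g-1) - 1$ crossings in its interior. Close up that arc along the subarc of $x$. The result is a simple closed curve $c$, which is essential because $x$ and $y$ are in minimal position. After a small isotopy $c$ meets $y$ at most $2g - 2$ times and $x$ at most $n/(2g-1)$ times. So $d(c,y) \leq 2$, and the lemma follows by induction on $k$.
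\end{proof}

A loop in $V$ is {\em separable} if it is freely homotopic in $V$ to a loop that misses some essential disk. Every automorphism of $\pi_1(V)$ is induced by a homeomorphism of $V$, so every element of a proper free factor is separable. The next lemma adapts Whitehead's cut vertex lemma \cite{Wh} to the single disk $A$. Using that lemma to forbid subwords is the idea of Minsky's blocking words \cite{Mi}.

\begin{lemma} \label{lemma:block}
Suppose a reduced separable loop $u$ reads a subarc $\beta$ of $b$. Then any essential simple closed curve $y \subset a \cup \beta$ has $d(a,y) \leq 4$.
\end{lemma}

\begin{proof}
If some component of $F - (a \cup \beta)$ is not a disk, it contains an essential simple closed curve, and $d(a,y) \leq 2$. So assume that all these components are disks. We first find a wave for $a$ that misses $\beta$.

Let $D$ be an essential disk that misses a loop homotopic to $u$. Fix a lift $\tilde D \subset \tilde V$, and color each end of $\tilde V$ according to the side of $\tilde D$ on which it lies. The color is locally constant, both colors occur, and the two ends of any lift of $u$ have the same color.

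Call a side of a lift of $A$ {\em mixed} if it contains ends of both colors. Every lift of $A$ is crossed by some lift of $u$, so some color occurs on both of its sides. Hence it has a mixed side. A nested sequence of distinct such sides would eventually miss the compact disk $\tilde D$, so there is a mixed side that contains no other. Let it be bounded by the lift $A_0$, and let $Y$ be the adjacent piece of $\tilde V$ cut along all the lifts of $A$. For each other lift $A'$ in the boundary of $Y$, the ends beyond $A'$ have a single color; give this color to $\bdd A'$. The ends beyond these disks $A'$ are dense among the ends on the chosen side of $A_0$. So both colors occur among the curves $\bdd A'$.

Let $S = Y \cap \bdd\tilde V$. It is a connected surface, bounded by $a_0 = \bdd A_0$ and the colored curves. Call the lifts to $S$ of the arcs of $\beta - a$ {\em edges}. Since $u$ reads $\beta$, each edge joins the boundaries of two distinct lifts of $A$ that are crossed consecutively by a lift of $u$. So an edge with no end on $a_0$ joins curves of the same color. The edges cut $S$ into compact disks, so the union of $\bdd S$ and the edges is connected. It follows that edges run from $a_0$ to curves of both colors.

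Choose two edges, adjacent along $a_0$, that lead to different colors, and follow the boundary of the disk between them. The color can change only on passing through $a_0$, so this disk has a second side on $a_0$. Let $\omega$ be an arc in the disk joining the two sides. Each arc of $a_0$ between the ends of $\omega$ contains the end of an edge that misses $\omega$ and leads to another boundary curve. So $\omega$ is not homotopic into $a_0$. Its projection to $F$, also denoted $\omega$, is an embedded wave for $a$ that misses $\beta$.

Let $b'$ be a close parallel copy of $b$. Within its component of $F - (a \cup \beta)$, arrange that $\omega$ crosses each of the $I$ arcs of $b' - a$ at most once. By Corollary \ref{cor:wave} it crosses at least $I/2$ of them. Since $a \cup b$ fills $F$ we have $I \geq 3$, so there are at least two crossings. Hence two crossings that are consecutive along $b'$ bound an arc of $b'$ that meets $a$ either once or twice. This arc and a subarc of $\omega$ form a simple closed curve $c$. It is essential, since a lift of it to $\hat F$ crosses some lift of $a$ exactly once. It misses $\beta$ and meets $a$ at most twice, so it meets $y$ at most twice. By Lemma \ref{lemma:distance}, $d(a,c) \leq 2$ and $d(c,y) \leq 2$.
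\end{proof}

\begin{thm} \label{thm:main}
Suppose $V \cup_F W$ is a genus $g \geq 2$ Heegaard splitting of a compact orientable $3$-manifold $M$, that $V$ is a handlebody, and that the splitting has distance at least $77$. Then:
\begin{enumerate}
\item A separable loop in $V$ that is null-homotopic in $M$ is null-homotopic in $V$. In particular, every proper free factor of $\pi_1(V)$ injects into $\pi_1(M)$.
\item Two separable loops in $V$ that are freely homotopic in $M$ are freely homotopic in $V$.
\end{enumerate}
\end{thm}

\begin{proof}
If (1) fails, there is a singular disk as in Section \ref{sect:singular} with separable boundary. If (1) holds and (2) fails, there is a singular annulus as in that section with both boundary loops separable. We show that in either case $d(a,b) \leq 76$.

Let $P = \Lambda$. Among essential loops $z$ with $|z|_b \leq P$, choose one for which $\mu = |z|_a$ is least. Splitting an essential loop at a double point leaves at least one essential loop, so we may take $z$ to be simple. For every $g \geq 2$,
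\begin{equation} \label{eq:numbers}
P < (2g-1)^{16} \qquad \text{and} \qquad 17gP < (2g-1)^{20}.
\end{equation}
Indeed it suffices to check $g = 2$, where these read $4 \cdot 10^7 < 3^{16}$ and $1.36 \cdot 10^9 < 3^{20}$. So Lemma \ref{lemma:distance} gives $d(z,b) \leq 32$. If $\mu \leq P$ then also $d(a,z) \leq 32$, and we are done.

Otherwise set $Q = \mu - 1 \geq \Lambda$. The pair $a, b$ is then $(P,Q)$-thick. By Proposition \ref{prop:green}, a reduced separable loop reads a subarc $\beta \subset b$ that meets $a$ in $t$ points, with $\mu \leq 16gPt$. These points cut $a$ into $t$ arcs, one of which meets $z$ at most $16gP$ times. Close up this arc along $\beta$ to get a simple closed curve $y \subset a \cup \beta$. (If $t = 1$ then $y = a$.) It is essential, since $a$ and $b$ are in minimal position, and
$$i(y,z) \leq 16gP + P \leq 17gP.$$
By Lemmas \ref{lemma:block} and \ref{lemma:distance},
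$$d(a,b) \leq d(a,y) + d(y,z) + d(z,b) \leq 4 + 40 + 32 = 76. \qedhere$$
\end{proof}

\begin{cor} \label{cor:spine}
Under the hypotheses of Theorem \ref{thm:main}, let $x_1, \dots, x_g$ be the images in $\pi_1(M)$ of any free basis of $\pi_1(V)$. Then any $g - 1$ of them freely generate a free group. Moreover, no tuple Nielsen equivalent to $(x_1, \dots, x_g)$ has a proper subtuple that generates $\pi_1(M)$.
\end{cor}

\begin{proof}
The first statement is a case of Theorem \ref{thm:main}(1). A Nielsen equivalent tuple is again the image of a free basis. If a proper subtuple generated, further Nielsen moves would make some entry trivial, contradicting the first statement.
\end{proof}

\section{Afterword: the size of the constant} \label{sect:afterword}

We have made no effort to optimize the number $77$, which is dictated by the case $g = 2$ of (\ref{eq:numbers}). The same proof gives better bounds as the genus grows. For $g \geq 10^8$ the exponents $16$ and $20$ can be replaced by $2$ and $3$, and then distance $15$ suffices.

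Some hypothesis stronger than strong irreducibility is needed. The genus two splitting of the Poincar\'e homology sphere has distance $2$, and the fundamental group is finite. So the least constant for which Theorem \ref{thm:main} holds lies between $3$ and $77$. We do not know whether it is $3$. Nor does the theorem decide which splittings of smaller distance satisfy the Freiheitssatz; these include the high genus examples of Casson and Gordon that Weidmann mentions.

\end{document}
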